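\documentclass[a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Sing}{\mathrm{Sing}\,}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\pf}[1]{\noindent{\bf Proof of #1}.\ }
\begin{document}
\title{{\bf Curvature semipositivity of pluricanonical systems of foliations}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}\noindent
We prove that the Narasimhan-Simha metric of an arbitrary holomorphic foliation on a smooth projective variety has semipositive curvature. Nothing is assumed about the rank, the singularities or the algebraicity of the leaves. The proof gives an optimal extension theorem for pluricanonical forms on transcendental leaves, and the invariance of their plurigenera outside a pluripolar set.
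\end{abstract}
\tableofcontents

\section{Introduction}

Consider a flat projective family $f:X\longrightarrow S$ whose general fiber has canonical singularities. The $L^{2/m}$-pseudonorms of the fibers define the Narasimhan-Simha metric on $mK_{X/S}$ (\cite{n-s}). Tsuji's theorem \cite[Theorem 1.1]{tu} says that this metric has semipositive curvature and extends across the bad fibers. Twisted versions are in \cite{b-p,p-t}, and Cao treated K\"ahler fibrations (\cite{c}). Recently Li, P\u aun, Wang and Zhou proved that pluricanonical forms extend from every fiber of a smooth K\"ahler family (\cite{lpwz}).

These results concern the fibers of a proper map. For such a map, the pluricanonical forms on a general fiber extend by the coherence of direct images. In this paper we replace the fibers by the leaves of a foliation, which may be noncompact, dense and accumulate at the singular set.

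Let $\F$ be a foliation on a smooth projective variety $X$, with canonical bundle $K_{\F}$, and put $X_{\reg}=X\setminus\Sing\F$. For a leaf $L$ with holonomy covering $\tilde L$ we set
\[
A_m(L):=\Big\{\eta\in H^0(\tilde L,mK_{\tilde L})\ ;\ \int_{\tilde L}|\eta|^{2/m}<\infty\Big\}.
\]
We call $\eta\in A_m(L)$ {\bf regular} if it stays holomorphic on the birational models of $X$ (Definition \ref{regular}). This is the counterpart of taking pluricanonical forms on a resolution of a singular fiber. For $x\in L$ and any lift $\tilde x\in\tilde L$ we define
\[
K_m(x):=\sup\Big\{|\eta(\tilde x)|^2\ ;\ \eta\in A_m(L)\mbox{ is regular},\ \int_{\tilde L}|\eta|^{2/m}\leq1\Big\},
\]
and we call $h_m:=1/K_m$ the {\bf Narasimhan-Simha metric} of $\F$. We write $N_m$ for the same supremum taken without the regularity condition.

\begin{theorem}\label{main}
Let $\F$ be any foliation on a smooth projective variety $X$. There is a pluripolar union of leaves $Z$ such that for every $m\geq1$ one of the following holds.
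\begin{enumerate}
\item $K_m=0$ on $X_{\reg}\setminus Z$.
\item The restriction of $h_m$ to $X_{\reg}\setminus Z$ extends to a singular hermitian metric on $mK_{\F}$ over the whole of $X$, with semipositive curvature current. $\square$
\end{enumerate}
\end{theorem}

The set $Z$ cannot be omitted (Example \ref{ex}). The next theorem gives cases in which the regularity condition or the set $Z$ disappears.

\begin{theorem}\label{special}
Let $X$ and $\F$ be as above.
\begin{enumerate}
\item If $\F$ has canonical singularities, then $K_m=N_m$ on $X_{\reg}$.
\item If $\F$ is nonsingular, or if $K_{\F}$ is nef and the singularities are arbitrary, then Theorem \ref{main} holds for $N_m$ with $Z=\emptyset$. $\square$
\end{enumerate}
\end{theorem}

Both theorems come from an extension theorem with optimal constant (Theorem \ref{extension}), which also contains Tsuji's theorem (Section \ref{families}). Another consequence is a foliated form of Siu's invariance of plurigenera (\cite{siu}). Let $P_m(L)\in\mathbb N\cup\{\infty\}$ be the dimension of the space of regular forms in $A_m(L)$.

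\begin{theorem}\label{pluri}
In the situation of Theorem \ref{main}, $P_m(L)$ is constant outside a pluripolar union of leaves. This constant is the maximum of $P_m$ over the leaves outside $Z$. $\square$
\end{theorem}

The closest earlier result on foliations that I know is Brunella's theorem on the plurisubharmonic variation of the leafwise Poincar\'e metric (\cite{br}). It is restricted to foliations by curves, as is pointed out in \cite{c-p}.

Several ideas are borrowed. The domain of existence of a first integral was used by Suzuki for foliations by curves on Stein manifolds (see \cite[Section 2.3]{br}). Guan and Zhou deduced positivity from optimal extension (\cite{g-z}). The passage from $L^2$ to $L^{2/m}$ is due to Berndtsson and P\u aun (\cite{b-p2}), and inductive constructions of metrics go back to Siu and Tsuji (\cite{siu,tu2}). The case $m=1$ follows quickly from the first two ideas. The difficulty lies in $m\geq2$, where one must control the forms near $\Sing\F$, although no general resolution of foliations is known. The main new step is Theorem \ref{approx}, which replaces such a resolution up to an arbitrarily small error.

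\begin{remark}
Two questions are not settled here. One is whether Theorem \ref{main} holds on compact K\"ahler manifolds. The other is whether it holds for $N_m$ in general, that is, if poles along exceptional divisors transverse to $\F$ are allowed. $\square$
\end{remark}

Section 2 contains preliminaries. Section 3 reduces positivity to the extension of forms. Section 4 proves the estimate near the singular set, and Section 5 proves the extension theorem and the results above. We work over $\mathbb C$.

\section{Preliminaries}

\subsection{Singular hermitian metrics}

A singular hermitian metric on a line bundle is written $e^{-\psi}$, and $\psi$ is called its {\bf weight}. The metric has semipositive curvature when $\psi$ is plurisubharmonic (psh). A weight $\psi$ on a canonical bundle defines a measure $e^{\psi}$, where $|dz_1\wedge\dots\wedge dz_n|^2$ stands for Lebesgue measure. We put $dd^c=\sqrt{-1}\partial\bar\partial$.

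A connected locally closed submanifold $X\subset\mathbb P^N$ is called {\bf admissible} if it has a smooth psh exhaustion function. Examples are projective manifolds, Stein manifolds and closed submanifolds of $\mathbb P^k\times(\mbox{ball})$. Let $A=\mathcal O_X(1)$, let $\phi_A$ be the Fubini-Study weight and let $\omega=dd^c\phi_A$. The norm of a section $s$ of $dA$ is denoted by $\|s\|$. If $s$ is a homogeneous polynomial of positive degree, then $X\setminus\{s=0\}$ is Stein, as one sees by adding $-\log\|s\|$ to the exhaustion. An upper semicontinuous function $u\not\equiv-\infty$ is {\bf $c\omega$-psh} if $u+c\phi_A$ is psh.

A {\bf system} $\sigma$ is a finite set of homogeneous polynomials $\sigma_0,\dots,\sigma_r$ of the same degree $a\geq1$. We set
\[
\phi_\sigma=\log\sum|\sigma_j|^2,\qquad\omega_\sigma=dd^c\phi_\sigma ,
\]
the latter being taken outside the base locus. We scale $\sigma$ so that $\phi_\sigma\leq a\phi_A$.

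We shall use two results of Darvas, Di Nezza and Lu. Let $X$ be compact of dimension $n$, let $\theta$ be a K\"ahler form, and let $V(\Psi)$ be the nonpluripolar Monge-Amp\`ere mass of a $\theta$-psh function $\Psi$.

\begin{theorem}(\cite[Theorem 2.3, Remark 2.5]{ddl1}, \cite[Lemma 4.3]{ddl2})\label{DDL}
All functions below are $\theta$-psh.
\begin{enumerate}
\item If $\Psi_k$ increases almost everywhere to $\Psi$, then $V(\Psi_k)\to V(\Psi)$.
\item If $\Psi'\leq\Psi$, $V(\Psi')>0$, $b>1$ and $b^nV(\Psi')>(b^n-1)V(\Psi)$, then there is a $\theta$-psh function $h$ with $h+(b-1)\Psi\leq b\Psi'$. $\square$
\end{enumerate}
\end{theorem}

\begin{corollary}\label{transfer}
Let $X$ be projective, and let $\Psi_k$ be $c\omega$-psh functions increasing almost everywhere to a $c\omega$-psh function $\Psi$. For every $\delta>0$ there are $k$ and a $\delta\omega$-psh function $u\leq0$ with $\Psi+u\leq\Psi_k$. $\square$
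\end{corollary}
\pf{Corollary \ref{transfer}} We may assume $\Psi\leq0$. For $\theta=(c+1)\omega$ all the masses are positive. Fix $b>\max(1,(c+1)/\delta)$. For large $k$, Theorem \ref{DDL} gives $h$ with $h+(b-1)\Psi\leq b\Psi_k$, and we may take $h\leq0$. Put $u=h/b$. $\square$

\subsection{Foliations and canonical singularities}

A {\bf foliation} $\F$ of rank $p$ on a connected complex manifold $X$ of dimension $n$ is a saturated coherent subsheaf $T_{\F}\subset T_X$ of rank $p$ which is closed under the Lie bracket. We assume $0<p<n$ and put $q=n-p$. The set $\Sing\F$ where $T_X/T_{\F}$ is not locally free has codimension at least $2$. The canonical bundle is $K_{\F}=(\bigwedge^pT_{\F})^*$, and we fix a smooth weight $\phi_{\F}$ on it. A leaf always means a leaf in $X_{\reg}$. A $(p,p)$-form such as $\omega_\sigma^p$ will be regarded as a measure on each leaf.

Let $X$ be projective. A {\bf model} is a birational morphism $\mu:X'\longrightarrow X$ from a smooth projective variety, equipped with the induced foliation $\F'$. Following McQuillan, $\F$ has {\bf canonical singularities} if the exceptional divisor $K_{\F'}-\mu^*K_{\F}$ is effective for every model.

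If $\mu$ is an isomorphism over some point of a leaf $L$, then $L$ corresponds to a leaf $L'$ of $\F'$. The holonomy coverings $\tilde L$ and $\tilde L'$ are identified outside proper analytic subsets.

\begin{definition}\label{regular}
A form $\eta\in A_m(L)$ is {\bf regular} if it extends holomorphically to $\tilde L'$ for every such model. $\square$
\end{definition}

\subsection{Holonomy tubes}

A {\bf foliated chart} is a coordinate open set $P\times B\subset X_{\reg}$ with coordinates $(z,t)$ whose plaques are the sets $P\times\{t\}$. Here $P\subset\mathbb C^p$ and $B\subset\mathbb C^q$ are balls centered at $0$. We write $|B|$ for the volume of $B$.

Consider the \'etale space of germs of holomorphic maps from $X$ to $B$. Let $\Omega$ be its connected component containing the germs of $t$. It is a complex manifold containing $P\times B$. It comes with a local biholomorphism and an evaluation map
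\[
\rho:\Omega\longrightarrow X,\qquad f:\Omega\longrightarrow B .
\]
Let $C$ be the critical set of $f$, and let $Y_t$ be the connected component of $f^{-1}(t)\setminus C$ containing $P\times\{t\}$. We call $U=\bigcup_{t\in B}Y_t$ the {\bf holonomy tube}. We usually omit $\rho^*$ from the notation.

\begin{lemma}\label{tube}
\begin{enumerate}
\item $Y_t$ is the holonomy covering of the leaf through $P\times\{t\}$, and $U$ is open in $\Omega$.
\item If $W\subset X$ is a Stein open set, then $\rho^{-1}(W)$ is Stein. $\square$
\end{enumerate}
\end{lemma}
\pf{Lemma \ref{tube}} 1. By the identity theorem the differential of $f$ annihilates $T_{\F}$. Hence $f$ defines $\F$ on $\Omega\setminus C$, and $\rho(\Omega\setminus C)\subset X_{\reg}$. In any foliated chart $(z',t')$, a point of $\Omega\setminus C$ is a germ $g(t')$ with $g$ locally biholomorphic. Such a germ continues along the whole plaque, so $Y_t$ is a covering of the leaf. A loop lifts to a loop exactly when the continuation of $t$ along it is $t$, that is, when its holonomy is trivial. Continuation through a finite chain of charts is possible for all nearby values of $t$, so $U$ is open.

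2. Let $D$ be a component of the space of germs of maps from $W$ to $\mathbb C^q$. By Rossi's theorem (\cite{ro}), it has an envelope of holomorphy $D\to D'$, where $D'$ is a Stein Riemann domain over $W$. The evaluation map extends to $D'$, and taking its germs gives a map $D'\to D$ over $W$. The two maps are mutually inverse by connectedness, so $D$ is Stein. Every component of $\rho^{-1}(W)$ is a component of the preimage of $B$ in such a $D$. $\square$\medskip

Write $df=df_1\wedge\dots\wedge df_q$. Multiplication by $df$ is a holomorphic map $\rho^*K_{\F}\to K_\Omega$ over $X_{\reg}$, and hence everywhere by Hartogs' theorem. It is an isomorphism outside $C$. We use it to identify $K_{Y_t}$ with $K_\Omega|_{Y_t}$.

\subsection{$L^2$ and $L^{2/k}$ extension}

In the next two statements, $W$ is a connected complex manifold and $f:W\to B$ is a holomorphic map with critical set $C$. We let $Y$ be a component of $f^{-1}(0)\setminus C$. We assume that $W\setminus H$ is Stein for some hypersurface $H\not\supset Y$, possibly empty. By Lemma \ref{tube} this holds for $(\Omega,Y_0)$ when $X$ is admissible.

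\begin{theorem}(\cite{bl,g-z})\label{OT}
Let $\psi$ be a psh weight on a line bundle $M$ over $W$. Every $\beta\in H^0(Y,K_Y+M)$ with $\int_Y|\beta|^2e^{-\psi}\leq1$ extends to $F\in H^0(W,K_W+M)$ with $\int_W|F|^2e^{-\psi}\leq|B|$. $\square$
\end{theorem}
When $W$ is Stein and $C=\emptyset$, this is the Ohsawa-Takegoshi theorem with optimal constant, with $\beta$ taken to be $0$ on the other components of the fiber. In general, remove $H$, and then remove the zero set of a holomorphic function vanishing on $C$ but not identically on $Y$. The resulting $F$ is locally $L^2$, so it extends across the removed sets.

\begin{lemma}(cf. \cite{b-p2})\label{iteration}
Let $\phi$ be a smooth psh weight on $M$, and let $\zeta\in H^0(Y,kK_Y+M)$ satisfy $\int_Y|\zeta|^{2/k}e^{-\phi/k}\leq1$. Suppose that $|\zeta|^2\leq e^{\psi}$ almost everywhere on $Y$ for some psh weight $\psi$ on $kK_W+M$. Then $\zeta$ extends to $F\in H^0(W,kK_W+M)$ with $\int_W|F|^{2/k}e^{-\phi/k}\leq|B|$. $\square$
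\end{lemma}
\pf{Lemma \ref{iteration}} Assume $\zeta\neq0$ and put $\psi_0=\psi$. Given $\psi_j$, apply Theorem \ref{OT} with the weight $(1-1/k)\psi_j+\phi/k$ to get an extension $F_{j+1}$ of $\zeta$. Put $\psi_{j+1}=\log|F_{j+1}|^2$. For a compact set $Q\subset W$ the numbers $I_j=\int_Qe^{(\psi_j-\phi)/k}$ are finite, and H\"older's inequality gives
\[
I_{j+1}\leq|B|^{1/k}I_j^{1-1/k}.
\]
Thus $\limsup I_j\leq|B|$ for every $Q$. By Montel's theorem a subsequence of $F_j$ converges to the required extension. $\square$\medskip

Note that no global integrability is required of $\psi$. We also need a lower bound for Bergman kernels on a leaf.

\begin{lemma}\label{peak}
Let $X$ be admissible and let $Y$ be the holonomy covering of a leaf. Let $\chi$ be a psh weight on a line bundle $M$ over $Y$, and let $\sigma$ be a system of degree $a$. For every $y\in Y$ outside the base locus there is $\beta\in H^0(Y,K_Y+M+(p+1)aA)$ with
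\[
\int_Y|\beta|^2e^{-\chi-(p+1)\phi_\sigma}\leq1,\qquad
|\beta(y)|^2\geq c_p\,\big(e^{\chi+(p+1)\phi_\sigma}\omega_\sigma^p\big)(y),
\]
where $c_p>0$ depends only on $p$. $\square$
\end{lemma}
\pf{Lemma \ref{peak}} We may assume that the right hand side is not zero. After a unitary change of $\sigma$, the functions $w_j=\sigma_j/\sigma_0$ $(j\geq1)$ vanish at $y$, and $dw_j|_Y$ vanishes at $y$ for $j>p$. Then $\omega_\sigma^p(y)$ is a constant depending on $p$ times $|dw_1\wedge\dots\wedge dw_p|^2$.

By Lemma \ref{tube}, $\Omega\setminus\{\sigma_0=0\}$ is Stein. Remove from it a hypersurface containing $C$ and missing $y$. What remains of $Y$ is a Stein manifold $Y'$. Trivialize $aA$ on $Y'$ by $\sigma_0$, and consider the Stein manifold
\[
W=\{(y',\xi)\in Y'\times\mathbb C\ ;\ |\xi|^2e^{\phi_\sigma(y')}<1\}.
\]
The map $\xi\cdot(w_1,\dots,w_p)$ sends $W$ to the unit ball. The punctured disc over $y$ is a component of the noncritical part of its zero fiber. Extend $d\xi$ from this disc by Theorem \ref{OT}, with the weight $\chi$, and expand the extension as $\sum_j\xi^jd\xi\wedge F_j$. Then $F_p(y)=\pm dw_1\wedge\dots\wedge dw_p$. Integration in $\xi$ gives
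\[
\int_{Y'}|F_p|^2e^{-\chi-(p+1)\phi_\sigma}\leq(p+1)\frac{\pi^p}{p!}\,e^{-\chi(y)}.
\]
The section $F_p\sigma_0^{p+1}$ is locally $L^2$, so it extends to $Y$. Normalize it. $\square$

\section{Narasimhan-Simha metrics of foliations}

The potential $N_m$ is defined for a foliation on any connected complex manifold $X$. We work in this generality throughout the section.

\subsection{Dependence on the leaves}

\begin{lemma}\label{usc}
$N_m$ is locally bounded and upper semicontinuous on $X_{\reg}$. $\square$
\end{lemma}
\pf{Lemma \ref{usc}} The submean inequality on plaques gives local boundedness. Let $x_j=(z_j,t_j)\to x=(z,0)$ in a foliated chart, and let $\eta_j$ be forms on $Y_{t_j}$ with $\int|\eta_j|^{2/m}\leq1$. Cover $Y_0$ by countably many product charts in $U$ on which $f$ is the projection. By Montel's theorem and a diagonal argument, a subsequence of $\eta_j$ converges in every one of these charts. The limit is a form $\eta$ on $Y_0$ with $\int|\eta|^{2/m}\leq1$ by Fatou's lemma, and $\eta_j(x_j)\to\eta(x)$. $\square$

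\subsection{Positivity from extension}

\begin{definition}
A form $\eta\in A_m(L)$ {\bf extends optimally} if the following holds. For every foliated chart with $P\times\{0\}\subset L$ and every identification of coverings $\tilde L=Y_0$, it extends to $F\in H^0(U,mK_U)$ with
\[
\int_U|F|^{2/m}\leq|B|\int_{\tilde L}|\eta|^{2/m}.\qquad\square
\]
\end{definition}

\begin{proposition}\label{positivity}
Let $X^\circ\subset X_{\reg}$ be a union of leaves of full measure. Suppose that every $\eta\in A_m(L)$ with $L\subset X^\circ$ extends optimally. Then either $N_m=0$ on $X^\circ$, or $\log N_m|_{X^\circ}$ extends to a psh weight on $mK_{\F}$ over $X$. $\square$
\end{proposition}
\pf{Proposition \ref{positivity}} Put $v=\log N_m$. Take a foliated chart with origin in $X^\circ$, and a form $\eta$ on $Y_0$ with $\int|\eta|^{2/m}=1$. Let $F$ be an optimal extension. By Fubini's theorem, $I(t)=\int_{Y_t}|F|^{2/m}$ has mean value at most $1$ on $B$. Almost everywhere on $P\times B$ we have
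\begin{equation}\label{below}
v(z,t)\geq\log|F(z,t)|^2-m\log I(t).
\end{equation}
By Jensen's inequality, the mean of $v$ on $P\times B$ is at least $\log|\eta(0)|^2$. So it is at least $v(0)$.

Let $\nu_\varepsilon$ be the normalized Lebesgue measure on
\[
\{(z,t)\ ;\ |Rt|<\varepsilon,\ |R'z+R''t|<\varepsilon\},
\]
where $R,R',R''$ are matrices with $R,R'$ invertible. Since $(R'z+R''t,Rt)$ are again foliated coordinates, we get
\begin{equation}\label{mean}
v(x)\leq(v*\nu_\varepsilon)(x)\qquad(x\in X^\circ)
\end{equation}
for all small $\varepsilon$, locally uniformly in $x\in X_{\reg}$.

If $v$ is not integrable near some point, then (\ref{mean}) shows that $v=-\infty$ on $X^\circ$ near that point. So the set of such points is open and closed. Since $X_{\reg}$ is connected, either $N_m=0$ on $X^\circ$ or $v$ is locally integrable.

In the second case, $\varepsilon^{-2}(v*\nu_\varepsilon-v)\geq0$ almost everywhere. As a distribution it tends to $\sum c_{j\bar k}\partial_j\bar\partial_kv$, where $(c_{j\bar k})$ is the covariance matrix of $\nu_1$. Every positive definite hermitian matrix arises in this way. Hence $v$ agrees almost everywhere with the psh function $\tilde v=\lim v*\nu_\varepsilon$. We have $\tilde v\leq v$ by Lemma \ref{usc}, and $\tilde v\geq v$ on $X^\circ$ by (\ref{mean}). Finally $\tilde v$ extends across $\Sing\F$, which has codimension at least $2$. $\square$

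\subsection{Foliations on Stein manifolds}

\begin{proposition}\label{stein}
If $X$ is Stein, then every $\eta\in A_m(L)$ extends optimally, for every leaf $L$. $\square$
\end{proposition}
\pf{Proposition \ref{stein}} Here $\Omega$ is Stein, and the closure $\bar Y$ of $Y_0$ is an irreducible component of $f^{-1}(0)$. It suffices to show that $\eta$, viewed as a section of $mK_\Omega$, is locally bounded on $\bar Y$. Indeed, a smooth weight plus a rapidly increasing convex function of a strictly psh exhaustion then dominates $\log|\eta|^2$, and Lemma \ref{iteration} applies.

Let $\nu:Y^\nu\to\bar Y$ be the normalization. By normality it is enough to show that $\eta\,df^m$ is holomorphic at each smooth point $y\in Y^\nu$ where $\nu^{-1}(C)$ is a smooth hypersurface $\{z_1=0\}$. Put $\alpha=dz_1\wedge\dots\wedge dz_p$. Apply Theorem \ref{OT} to this branch in a small ball around $\nu(y)$. It shows that $\alpha\wedge df$ and $z_j\alpha\wedge df$ are restrictions of holomorphic $n$-forms $F_0$ and $F_j$. On the branch we have
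\[
d(F_1/F_0)\wedge\dots\wedge d(F_p/F_0)\wedge df=F_0 .
\]
Since $df$ vanishes at $\nu(y)$, this is incompatible with $F_0(\nu(y))\neq0$. Thus $\alpha\wedge df$ is holomorphic and vanishes along $z_1=0$. By integrability, $\eta/\alpha^m$ has a pole of order at most $m-1$ there. So $\eta\,df^m$ is holomorphic. $\square$

\begin{corollary}\label{bounded}
For any $X$, the function $N_me^{-m\phi_{\F}}$ is bounded near every point of $X$, including the points of $\Sing\F$. $\square$
\end{corollary}
\pf{Corollary \ref{bounded}} Let $W\subset X$ be a coordinate ball. The holonomy coverings of $\F|_W$ are open subsets of those of $\F$, as both are sets of germs. So $N_m$ is at most the potential of $\F|_W$. By Propositions \ref{positivity} and \ref{stein}, the logarithm of the latter is $-\infty$ or extends to a psh weight over $W$. $\square$

\section{The estimate near the singular set}

In this section $X\subset\mathbb P^N$ is projective and $\F$ is arbitrary. We may assume that no homogeneous coordinate $x_0,\dots,x_N$ vanishes identically on $X$. Norms on $K_{\F}$ are taken with respect to $\phi_{\F}$. {\bf Quasi-everywhere} means outside a pluripolar set. A countable union of locally pluripolar sets lies in the polar set of an $\omega$-psh function (\cite[Theorem 7.2]{gu-ze}).

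\subsection{Completion of the leaves}

Put $(X_0,\F_0)=(X,\F)$. By Hironaka's theorem, choose models $X_{i+1}\to X_i$ which are isomorphisms over $X_{i,\reg}$ and for which the preimage of $\Sing\F_i$ is a divisor. Then
\[
\hat X:=\bigcup_{i\geq0}X_{i,\reg}
\]
is an increasing union of open sets. It is a complex manifold with a nonsingular foliation. A leaf $L$ of $\F$ is open and dense in a leaf $L_i$ of $\F_i$, and $\hat L=\bigcup L_i$ is a leaf in $\hat X$. Every regular form in $A_m(L)$ belongs to $A_m(\hat L)$. Let $\hat N_m$ be the potential $N_m$ of $\hat X$.

\begin{theorem}\label{approx}
For every $\delta>0$ there are a $\delta\omega$-psh function $u$ and a system $\sigma$ such that
\[
\hat N_m^{1/m}\,e^{u}\leq\omega_\sigma^p
\]
quasi-everywhere on $X_{\reg}$, for all $m\geq1$. $\square$
\end{theorem}

We set $\Phi=\sup_m\frac1{2m}\log(\hat N_me^{-m\phi_{\F}})$ on $X_{\reg}$. The plan is to use rational functions as coordinates on the leaves. Where $\Phi$ is large in these coordinates, the inverse coordinate map has a small radius of convergence. Its Taylor coefficients then supply better coordinates.

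\subsection{Rational coordinates on the leaves}

A {\bf frame} is a tuple $g=(g_1,\dots,g_p)$ of rational functions such that the rational section $J_g=dg_1\wedge\dots\wedge dg_p|_{\F}$ of $K_{\F}$ is not zero. Let $D_1,\dots,D_p$ be the rational vector fields tangent to $\F$ with $D_ig_j=\delta_{ij}$. They commute, because $[D_i,D_j]$ is tangent to $\F$ and annihilates $g$. For a multi-index $\alpha\neq0$ put
\[
s_{jl\alpha}=x_j^{|\alpha|+1}D^\alpha(x_l/x_j),\qquad
\Psi_{g,k}=\max_{j,l,\ 1\leq|\alpha|\leq k}\frac1{|\alpha|}\log\frac{\|s_{jl\alpha}\|}{\alpha!}.
\]
Here $s_{jl\alpha}$ is a rational section of $(|\alpha|+1)A$.

Choose a homogeneous polynomial $b\not\equiv0$ on $X$ whose divisor dominates the poles of the $D_i$. We also require $b$ to vanish on $\Sing\F$, on the poles of the $g_i$ and on the zeros of $J_g$. Then $b^{2|\alpha|}s_{jl\alpha}$ is holomorphic. Hence the functions $\Psi_{g,k}+2\log\|b\|$ are $c\omega$-psh, with $c$ independent of $k$.

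By Cauchy's estimates for the joint flow of the $D_i$, these functions are uniformly bounded above on some open set. Being $c\omega$-psh, they are uniformly bounded above on $X$. Write $\Psi_g+2\log\|b\|$ for the upper semicontinuous envelope of their supremum.

\begin{lemma}\label{radius}
There is a constant $C$ such that $\Phi\leq\log\|J_g\|+p\Psi_g+C$ quasi-everywhere. $\square$
\end{lemma}
\pf{Lemma \ref{radius}} Put $c_0=1/(N+2)$. Let $R$ be rational. Let $V\subset\{b\neq0\}$ be a coordinate ball on which $\Psi_g<R$ and $\|x_j\|>c_0$ for some $j$. By upper semicontinuity and a countable covering, it suffices to prove $\Phi\leq\log\|J_g\|+pR+C$ quasi-everywhere on each ball $V'\Subset V$, with $C$ depending only on $N$ and $p$.

The series
\[
\sum_\alpha D^\alpha(x_l/x_j)(x)\,\frac{y^\alpha}{\alpha!}
\]
converge locally uniformly for $x\in V$ and $\max|y_i|<c_0e^{-R}$. They define a holomorphic map $\Gamma(x,y)$, which is the joint flow of the $D_i$ for small $y$. By the identity theorem, $\Gamma$ takes values in $X$, each $\Gamma(x,\cdot)$ is tangent to $\F$, and
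\begin{equation}\label{inverse}
g(\Gamma(x,y))=g(x)+y\quad\mbox{wherever }b(\Gamma(x,y))\neq0 .
\end{equation}
Since $\Gamma(x,0)=x$, the generic rank of $\Gamma$ is $n$. Let $\Delta$ be the polydisc of radius $r=c_0e^{-R}/2$.

Let $\Gamma_i$ be the meromorphic lift of $\Gamma$ to $X_i$. It is holomorphic outside codimension $2$. Only finitely many divisorial components $E$ of $\Gamma^{-1}(\Sing\F)$ meet $V'\times\Delta$. For such an $E$, let $e_i<\infty$ be the least vanishing order along $E$ of the $n\times n$ minors of the differential of $\Gamma_i$.

If $\Gamma_i(E)\subset\Sing\F_i$, then $\Gamma_{i+1}(E)$ lies in the exceptional divisor of $X_{i+1}\to X_i$. The Jacobian of that morphism vanishes there, so $e_{i+1}<e_i$. Therefore $\Gamma_i(E)\not\subset\Sing\F_i$ for large $i$. It follows that $\Gamma$ lifts to a holomorphic map
\[
(V'\times\Delta)\setminus\Sigma\longrightarrow\hat X ,
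\]
where $\Sigma$ is analytic of codimension at least $2$.

For $x$ outside a countable union of submanifolds of positive codimension, the slice $\Sigma_x$ has codimension at least $2$ in $\Delta$. Then $\Delta\setminus\Sigma_x$ is simply connected. So $\Gamma(x,\cdot)$ lifts to a map $\gamma$ from $\Delta\setminus\Sigma_x$ to the holonomy covering of the leaf $\hat L\ni x$. By (\ref{inverse}), $\gamma$ is injective outside a hypersurface.

Let $\eta\in A_m(\hat L)$ satisfy $\int|\eta|^{2/m}\leq1$. Write $\gamma^*\eta=a(y)(dy_1\wedge\dots\wedge dy_p)^m$. The function $a$ is holomorphic on $\Delta$ by Hartogs' theorem, and $\int_\Delta|a|^{2/m}\leq1$. Hence $|a(0)|^{2/m}\leq(\pi r^2)^{-p}$. Since $\eta(x)=a(0)J_g(x)^m$, the lemma follows. $\square$

\subsection{Improvement of the coordinates}

For a frame $g$ and a finite nonempty set $G$ of frames we put
\[
\ell_g=\log\|J_g\|-2\sum_i\log^+|g_i|,\qquad\ell_G=\max_{g\in G}\ell_g .
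\]
The function $\ell_g$ is unchanged if some $g_i$ is replaced by $1/g_i$. We may therefore assume that $G$ is stable under these replacements.

\begin{lemma}\label{improve}
For every $G$ and $\delta>0$ there are a finite set of frames $G'\supset G$ and a $\delta\omega$-psh function $u\leq0$ such that quasi-everywhere
\[
\Phi-\ell_{G'}\leq\max\Big\{\Big(1-\frac1{8p}\Big)(\Phi-\ell_G),\ -u\Big\}.\qquad\square
\]
\end{lemma}
\pf{Lemma \ref{improve}} Put $\delta'=\delta/16p$. Apply Corollary \ref{transfer} for each $g\in G$ and add the resulting functions. We get $k$ and a $\delta'\omega$-psh function $u_1\leq0$ with $\Psi_g+u_1\leq\Psi_{g,k}$ for all $g\in G$.

Let $\mathcal H$ be the finite set of nonzero functions $D^\alpha(x_l/x_j)$ with $0\leq|\alpha|\leq k$, formed with the frames in $G$. Choose a homogeneous polynomial $b'\not\equiv0$ on $X$ with $\|b'\|\,|h|^{\pm1}\leq1$ for all $h\in\mathcal H$. For a large integer $M$, the function $u_2=M^{-1}\log\|b'\|\leq0$ is $\delta'\omega$-psh, and
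\begin{equation}\label{size}
\big|\log|h|\big|\leq-Mu_2\qquad(h\in\mathcal H).
\end{equation}
Let $G'$ consist of $G$ and of all frames obtained from some $g\in G$ by replacing one entry by $h\xi^e$, where $h,\xi\in\mathcal H$ and $e$ is an integer with $|e|\leq M+1$. Put $u=8p(u_1+u_2-C_0)$, where $C_0$ exceeds $\log(2M+2)$ and the constants of Lemma \ref{radius}.

Fix a point outside the exceptional sets above and outside the zeros and poles of the finitely many rational sections involved. All functions are now evaluated at this point. Put $\kappa=(\Phi-\ell_G)/8p$. If $8p\kappa\leq-u$ there is nothing to prove. So assume
\[
\kappa>C_0-u_1-u_2 .
\]
We must show that $\ell_{G'}\geq\ell_G+\kappa$.

Choose $g\in G$ with $\ell_g=\ell_G$ and all $|g_i|\leq1$. Replacing $g_i$ by a function $h$ multiplies $J_g$ by $D_ih$. So it increases $\ell_g$ by
\begin{equation}\label{gain}
\log|D_ih|-2\log^+|h|=\log|D_ih/h|-\big|\log|h|\big| .
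\end{equation}

By Lemma \ref{radius} we have $8\kappa\leq\Psi_{g,k}-u_1+C_0$, and so $\Psi_{g,k}\geq7\kappa$. Thus $\log\|s_{jl\alpha}\|\geq7r\kappa$ for some $j,l,\alpha$ with $1\leq r=|\alpha|\leq k$. Put $\lambda=-\log\|x_j\|\geq0$. Let $h_0=x_l/x_j,\ h_1,\dots,\ h_r=D^\alpha h_0$ be obtained by applying one derivation at a time. Then
\[
\log|h_0|\leq\lambda,\qquad\log|h_r|\geq\lambda+r(7\kappa+\lambda).
\]
Hence there are $h\in\{h_0,\dots,h_{r-1}\}$ and $i$ with
\begin{equation}\label{steep}
\log|D_ih/h|\geq7\kappa+\lambda .
\end{equation}

Let $\xi=h_\mu$ be the first term of the sequence with $\log|h_\mu|\geq\kappa$. If $\mu\geq1$ and $\log|\xi|\geq3\kappa$, then (\ref{gain}), applied to $h_{\mu-1}$ and the derivation taking it to $\xi$, is at least $\kappa$, and we are done. In the remaining cases
\[
\kappa\leq\log|\xi|\leq3\kappa+\lambda .
\]
Choose the integer $e$ with $|h\xi^e|\leq1<|h\xi^{e+1}|$. By (\ref{size}) we have $|e|\leq M$. Both $h'=h\xi^e$ and $h''=h\xi^{e+1}$ have logarithmic modulus at most $3\kappa+\lambda$ in absolute value. Moreover
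\[
\frac{D_ih}{h}=(e+1)\frac{D_ih'}{h'}-e\,\frac{D_ih''}{h''}.
\]
By (\ref{steep}), the quantity (\ref{gain}) for one of $h',h''$ is at least
\[
7\kappa+\lambda-\log(2M+2)-(3\kappa+\lambda)\geq\kappa .\qquad\square
\]

\pf{Theorem \ref{approx}} Let $c_*$ be the infimum of the numbers $c>0$ such that $\Phi+w\leq\ell_G$ quasi-everywhere for some $G$ and some $c\omega$-psh function $w\leq0$. For a single frame, Lemma \ref{radius} gives
\[
\Phi-\ell_g\leq C-2p\log\|b\|+2\sum\log^+|g_i| .
\]
The right hand side is at most $-\log\|b''\|$ for a suitable homogeneous polynomial $b''$. So $c_*<\infty$.

Lemma \ref{improve} allows us to replace $(G,w)$ by $(G',(1-\frac1{8p})w+u)$. Therefore $c_*\leq(1-\frac1{8p})c_*$, that is, $c_*=0$. Take $G$ and $w$ with $c\leq\delta/2$.

The entries $h$ of the frames in $G$ define a rational map to a product of projective lines. Let $\sigma$ be a system defining its composition with the Segre embedding. Then $\omega_\sigma=\sum_hdd^c\log(1+|h|^2)$ on a Zariski open set, and so
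\[
\omega_\sigma^p\geq\frac{|J_g|^2}{\prod_i(1+|g_i|^2)^2}\geq4^{-p}e^{2\ell_g+\phi_{\F}}\qquad(g\in G).
\]
Take $u=2w-p\log4$. $\square$

\section{Extension of pluricanonical forms}

\subsection{Tame forms}

\begin{definition}
Let $X$ be admissible. A form $\eta\in A_m(L)$ is {\bf tame} if there are positive numbers $\delta_i\downarrow0$, $\delta_i\omega$-psh functions $u_i\leq0$, constants $C_i$, and systems $\sigma^{(i)}$ whose base loci do not contain $L$, such that almost everywhere on $\tilde L$
\[
u_i\to0\qquad\mbox{and}\qquad|\eta|^{2/m}e^{u_i}\leq C_i\,\omega_{\sigma^{(i)}}^p .\qquad\square
\]
\end{definition}

\begin{theorem}\label{extension}
For any foliation on an admissible manifold, every tame form extends optimally. $\square$
\end{theorem}
\pf{Theorem \ref{extension}} Fix a foliated chart and put $Y=Y_0$. Normalize $\int_Y|\eta|^{2/m}=1$, and put $\varphi=\frac1m\log|\eta|^2$. In Steps 1 and 2 we fix $i$ and drop it from the notation. Let $a$ be the degree of $\sigma$, and set
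\[
j_k=\lceil k\delta\rceil+(p+1)a,\qquad\chi_k=ku+\lceil k\delta\rceil\phi_A+(p+1)\phi_\sigma .
\]
Then $\chi_k\leq j_k\phi_A$, and $\chi_k-(p+1)\phi_\sigma$ is psh.\medskip

\noindent{\it Step 1. There are psh weights $\psi_k$ on $kK_\Omega+j_kA$ with $\psi_k\geq k\varphi+\chi_k$ almost everywhere on $Y$.}

Take $\psi_0=\chi_0$. Given $\psi_k$, let $\mathcal K$ be the Bergman kernel of $(k+1)K_\Omega+j_kA$ on $\Omega$ with weight $\psi_k$. Apply Lemma \ref{peak} with total weight $k\varphi+\chi_k$. The sections it provides have norm at most $1$ with respect to $\psi_k$. By Theorem \ref{OT} they extend to $\Omega$ with squared norm at most $|B|$. Using tameness, we obtain almost everywhere on $Y$
\[
\mathcal K\geq\frac{c_p}{|B|}\,e^{k\varphi+\chi_k}\omega_\sigma^p\geq c\,e^{(k+1)\varphi+\chi_k+u},
\]
with $c>0$. Put $\psi_{k+1}=\log(\mathcal K/c)+(j_{k+1}-j_k)\phi_A$.\medskip

\noindent{\it Step 2.} Consider all weights $\theta$ on $K_\Omega$ such that $\theta+2\delta\phi_A$ is psh and $\int_\Omega e^\theta\leq|B|$. They are locally uniformly bounded above by the submean inequality. Let $\Theta$ be the upper semicontinuous envelope of their supremum. {\it We claim that $\Theta\geq\varphi+u$ almost everywhere on $Y$.}

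Take $y\in Y$ outside the base locus, with $\varphi(y)$ and $u(y)$ finite and $\omega_\sigma^p(y)\neq0$. Let $k$ be a large multiple of $m$. Lemma \ref{peak} gives $\beta\in H^0(Y,K_Y+j_kA)$ with
\[
\int_Y|\beta|^2e^{-\chi_k}\leq1,\qquad|\beta(y)|^2\geq c_p(e^{\chi_k}\omega_\sigma^p)(y).
\]
Put $\zeta=\eta^{k/m}\beta$. By Step 1 we have $\int_Y|\zeta|^2e^{-\psi_k}\leq1$. So $\zeta$ has a holomorphic extension $F'$ to $\Omega$. By H\"older's inequality
\[
\int_Y\big(|\zeta|^2e^{-j_k\phi_A}\big)^{\frac1{k+1}}\leq\Big(\int_Ye^\varphi\Big)^{\frac k{k+1}}\Big(\int_Y|\beta|^2e^{-j_k\phi_A}\Big)^{\frac1{k+1}}\leq1 .
\]
Apply Lemma \ref{iteration} with $\psi=\log|F'|^2$. It gives an extension $F$ of $\zeta$ such that
\[
\theta=\frac{\log|F|^2-j_k\phi_A}{k+1}
\]
satisfies $\int_\Omega e^\theta\leq|B|$. For large $k$ we have $j_k\leq2\delta(k+1)$. Hence
\[
\Theta(y)\geq\theta(y)\geq\frac{k(\varphi(y)+u(y))-C(y)}{k+1},
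\]
where $C(y)$ does not depend on $k$. Letting $k\to\infty$ proves the claim.\medskip

\noindent{\it Step 3.} As $i\to\infty$, the weights $\Theta=\Theta_i$ decrease. Their limit $\Theta_\infty$ is at least $\varphi$ almost everywhere on $Y$. In particular it is not identically $-\infty$, so it is a psh weight on $K_\Omega$. Lemma \ref{iteration} with $\psi=m\Theta_\infty$ and trivial $M$ completes the proof. $\square$

\subsection{Proofs of Theorems \ref{main}, \ref{special} and \ref{pluri}}

\pf{Theorem \ref{main}} Apply Theorem \ref{approx} with $\delta_i=2^{-i}$, and normalize $\sup u_i=0$. We obtain
\begin{equation}\label{tame}
\hat N_m^{1/m}e^{u_i}\leq C_i\,\omega_{\sigma^{(i)}}^p\qquad(i,m\geq1)
\end{equation}
outside the polar set of an $\omega$-psh function $u_0\leq0$. We may assume that this polar set contains all the base loci.

Sup-normalized $\omega$-psh functions are bounded in $L^1$. So $w=\sum_{i\geq0}u_i$ converges in $L^1$ and is $2\omega$-psh. Let $Z$ be the union of the leaves on which $w\equiv-\infty$. Let $L\not\subset Z$ and $\eta\in A_m(\hat L)$. Then $w$ is finite almost everywhere on $L$. Therefore (\ref{tame}) holds and $u_i\to0$ almost everywhere on $L$.

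We first show that $\eta$ is regular. Otherwise it has a pole along a hypersurface $\{z_1=0\}$ of $\tilde L'$, for some model $X'$. Near a general point of that hypersurface $\sigma^{(i)}$ defines a holomorphic map on $\tilde L'$. So (\ref{tame}) gives $e^{u_i}\leq C|z_1|^{2/m}$ there. Thus the generic Lelong numbers of the $u_i$ along this hypersurface have a common positive lower bound. This contradicts $w\not\equiv-\infty$ on $L$. Hence the regular forms in $A_m(L)$ are exactly the elements of $A_m(\hat L)$, and $K_m=\hat N_m$ on $X_{\reg}\setminus Z$.

Next we show that $\eta$ extends optimally on $\hat X$. Pulling back $u_i$ and $\sigma^{(i)}$ shows that $\eta$ is tame on every $X_j$. Take a foliated chart of $\hat X$. By Montel's theorem we may shrink it slightly, and so assume that it lies in $X_{j,\reg}$ for all large $j$. Theorem \ref{extension} gives an optimal extension to its holonomy tube in each such $X_j$. These tubes are increasing open subsets of the tube in $\hat X$. They exhaust it, because every path in a leaf is compact. Montel's theorem gives an optimal extension to their union.

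Now apply Proposition \ref{positivity} to $\hat X$ and the union of the leaves $\hat L$ with $L\not\subset Z$. If $K_m$ does not vanish identically on $X_{\reg}\setminus Z$, we get a psh weight on $X_{\reg}$ equal to $\log K_m$ outside $Z$. It extends across $\Sing\F$. $\square$\medskip

\pf{Theorem \ref{special}} 1. By Corollary \ref{bounded}, every $\eta\in A_m(L)$ is bounded as a section of $mK_{\F}$. If $K_{\F'}-\mu^*K_{\F}$ is effective, it is also bounded as a section of $mK_{\F'}$. So it extends to $\tilde L'$.

2. By Proposition \ref{positivity} it suffices to show that every $\eta\in A_m(L)$ extends optimally. If $\F$ is nonsingular, then $|\eta|^{2/m}\leq C\omega^p$ by Lemma \ref{usc}. So $\eta$ is tame with $u_i=0$.

Suppose that $K_{\F}$ is nef. In the proof of Theorem \ref{extension} take $u=0$ and $\sigma=(x_0,\dots,x_N)$, so that $\chi_k=j_k\phi_A$. The inequality in the definition of tameness was used only in Step 1. The ample bundle $kK_{\F}+j_kA$ has a smooth psh weight. By Corollary \ref{bounded}, after adding a constant it dominates $k\varphi+\chi_k$. Its image under $\rho^*K_{\F}\to K_\Omega$ is a weight $\psi_k$ as in Step 1. Steps 2 and 3 are unchanged. $\square$\medskip

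\pf{Theorem \ref{pluri}} Work on $\hat X$. In a foliated chart, let $j^k\eta$ be the vector of the $z$-derivatives of $\eta$ of order at most $k$. Put
\[
v_{r,k}(x)=\sup\log|j^k\eta_1\wedge\dots\wedge j^k\eta_r|^2(x),
\]
where $\hat L\ni x$ and the $\eta_l\in A_m(\hat L)$ satisfy $\int|\eta_l|^{2/m}\leq1$. A change of chart alters $v_{r,k}$ by a locally bounded function. It is upper semicontinuous by the proof of Lemma \ref{usc}.

For optimal extensions $F_l$ of the $\eta_l$, inequality (\ref{below}) becomes
\[
v_{r,k}\geq\log|j^kF_1\wedge\dots\wedge j^kF_r|^2-m\sum_l\log I_l(t).
\]
So the proof of Proposition \ref{positivity} applies. On $X_{\reg}\setminus Z$, the function $v_{r,k}$ is either identically $-\infty$ or agrees in each chart with a psh function.

If $P_m(L)\geq r$ for one leaf $L\not\subset Z$, the second case occurs for large $k$. Then $P_m\geq r$ outside a pluripolar set. Take the union of these sets over all such $r$. $\square$

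\subsection{Projective families}\label{families}

We explain how \cite[Theorem 1.1]{tu} follows from the above, with the exact value of the metric on every canonical fiber. Let $f:X\to S$ be a flat projective family with connected fibers over a manifold. We take $X$ normal and $K_{X/S}$ $\mathbb Q$-Cartier, so that weights on it make sense. Assume that the general fiber has canonical singularities.

The assertion is local on $S$, so let $S$ be a small ball. A projective resolution $X'\to X$ which is an isomorphism over the smooth locus is admissible. The fibers define a foliation $\F$ on $X'$.

If $X_s$ has canonical singularities, its smooth locus is a Zariski open subset of a leaf $L$ with trivial holonomy. The space $A_m(L)$ consists of the $m$-canonical forms on a projective resolution of $X_s$. These forms are tame: take $u_i=0$, and let $\sigma$ define a projective embedding of that resolution.

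If these spaces are not all zero, Theorem \ref{extension} and Proposition \ref{positivity} give a psh weight on $mK_{\F}$. Through the natural map $K_{\F}\to K_{X'/S}$ we get a psh weight on $mK_{X/S}$ over the smooth locus of $X$. It extends to $X$ by normality. On the smooth locus of each canonical fiber it equals the logarithm of the Narasimhan-Simha potential. Both weights are psh on that fiber, so they agree on all of it.

\begin{example}\label{ex}
Let $T$ be a curve of genus at least $2$, and let $X$ be the blowing up of $T\times\mathbb P^1$ at a point $(o,0)$. The foliation by the fibers over $\mathbb P^1$ has one singular point. It is given there by $d(xy)=0$, which is canonical.

The leaves over $t\neq0$ are copies of $T$, and on them $K_m$ is the potential of $T$. One leaf over $0$ is $T\setminus\{o\}$. For $m\geq2$ the system $|mK_T+o|$ is free, so this leaf carries an $L^{2/m}$ form with a simple pole at $o$. Hence $K_m$ on this leaf differs from the potential of $T$. Thus the leaf must belong to $Z$ in Theorem \ref{main}. $\square$
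\end{example}

\begin{thebibliography}{99}
\bibitem{b-p} B. Berndtsson and M. P\u aun, Bergman kernels and the pseudoeffectivity of relative canonical bundles, Duke Math. J. 145 (2008).
\bibitem{b-p2} B. Berndtsson and M. P\u aun, Bergman kernels and subadjunction, arXiv:1002.4145.
\bibitem{bl} Z. B\l ocki, Suita conjecture and the Ohsawa-Takegoshi extension theorem, Invent. Math. 193 (2013).
\bibitem{br} M. Brunella, Uniformisation of foliations by curves, arXiv:0802.4432.
\bibitem{c} J. Cao, Ohsawa-Takegoshi extension theorem for compact K\"ahler manifolds and applications, arXiv:1404.6937.
\bibitem{c-p} J. Cao and M. P\u aun, Remarks on relative canonical bundles and algebraicity criteria for foliations in K\"ahler context, arXiv:2502.02183.
\bibitem{ddl1} T. Darvas, E. Di Nezza and C. H. Lu, Monotonicity of nonpluripolar products and complex Monge-Amp\`ere equations with prescribed singularity, Anal. PDE 11 (2018).
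\bibitem{ddl2} T. Darvas, E. Di Nezza and C. H. Lu, The metric geometry of singularity types, J. Reine Angew. Math. 771 (2021).
\bibitem{g-z} Q. Guan and X. Zhou, A solution of an $L^2$ extension problem with an optimal estimate and applications, Ann. of Math. 181 (2015).
\bibitem{gu-ze} V. Guedj and A. Zeriahi, Intrinsic capacities on compact K\"ahler manifolds, J. Geom. Anal. 15 (2005).
\bibitem{lpwz} Y. Li, M. P\u aun, Z. Wang and X. Zhou, Psh variation of singular K\"ahler-Einstein metrics and invariance of plurigenera for smooth K\"ahler families, arXiv:2610.07826.
\bibitem{n-s} M. S. Narasimhan and R. R. Simha, Manifolds with ample canonical class, Invent. Math. 5 (1968).
\bibitem{p-t} M. P\u aun and S. Takayama, Positivity of twisted relative pluricanonical bundles and their direct images, J. Algebraic Geom. 27 (2018).
\bibitem{ro} H. Rossi, On envelopes of holomorphy, Comm. Pure Appl. Math. 16 (1963).
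\bibitem{siu} Y.-T. Siu, Extension of twisted pluricanonical sections with plurisubharmonic weight and invariance of semipositively twisted plurigenera for manifolds not necessarily of general type, in: Complex geometry (G\"ottingen, 2000), Springer, 2002.
\bibitem{tu} H. Tsuji, Curvature semipositivity of relative pluricanonical systems, arXiv:math/0703729.
\bibitem{tu2} H. Tsuji, Dynamical construction of K\"ahler-Einstein metrics, Nagoya Math. J. 199 (2010).
\end{thebibliography}
\end{document}
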